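# Every closed conformal surface is a Willmore surface in ℝ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every compact Riemann surface, and every closed non-orientable surface with a conformal structure, admits an unbranched conformal Willmore immersion into $\mathbb R^3$. The regular homotopy class can be prescribed. The Willmore energy can be any multiple of $4\pi$ above an explicit bound that is linear in the genus. The immersions are inversions of complete minimal surfaces with embedded planar ends.

## 1. Introduction

An immersion $f:\Sigma\to\mathbb R^3$ of a closed surface is *Willmore* if it is critical, under all variations, for $\mathcal W(f)=\int_\Sigma H^2\,dA$. Garsia [Ga] answered a question of Klein by showing that every compact Riemann surface embeds conformally in $\mathbb R^3$. This raises the problem of realizing a given Riemann surface as a critical point of $\mathcal W$, at least under conformal variations; see [BPP]. We show that a genuine Willmore immersion always exists.

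### Previous results

Bryant [Br2] showed that inversions of complete minimal surfaces of finite total curvature with embedded planar ends are Willmore immersions, and that all Willmore spheres arise in this way.

* **Low genus.** Minimal spheres with $n$ embedded planar ends exist exactly for $n\ne2,3,5,7$ (Bryant, Peng–Xiao, S. Heller; see [Br3, Br4, He]). Kusner [Ku] and Bryant [Br3] constructed projective planes. Kusner and Schmitt [KS] constructed four-ended tori of every conformal type, and a four-ended Klein bottle. They left higher genus open because of the difficulty of removing periods and branch points.
* **Higher genus.** Willmore surfaces of every genus come from minimal surfaces in $S^3$ [La] and from minimization [BK]. Neither method prescribes the conformal structure. See the survey [HP].
* **The constrained problem.** A conformal class containing an immersion of energy below $8\pi$ has a smooth minimizer [KSch, KL, Ri]. Without this bound the method allows branch points. These minimizers solve the Willmore equation only up to a Lagrange multiplier.
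* **Arbitrary conformal type.** Every compact Riemann surface has a conformal minimal immersion in $S^4$ [Br1], hence a Willmore immersion in $\mathbb R^4$. Every finitely punctured compact Riemann surface has a complete conformal minimal immersion of finite total curvature in $\mathbb R^3$; see [Pi, AL]. Those constructions use ends of high multiplicity, which become branch points after inversion.

To my knowledge, there was no genus $g\ge2$ for which every Riemann surface was known to admit an unbranched conformal Willmore, or even constrained Willmore, immersion in $\mathbb R^3$.

### The new result

Let $\Sigma$ be a closed connected surface with a conformal structure. If $\Sigma$ is orientable, orient it and put $M=\Sigma$. Otherwise let $M$ be the orientation double cover, with antiholomorphic deck involution $\tau$. Let $g$ be the genus of $M$, and set
$$
N=\begin{cases}22g+14&\text{if $\Sigma$ is orientable,}\\ 28g+17&\text{if $\Sigma$ is non-orientable.}\end{cases}
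$$

**Theorem.** *Let $f_0:\Sigma\to\mathbb R^3$ be any smooth immersion and let $n\ge N$ be an integer. There is a real-analytic conformal Willmore immersion $f:\Sigma\to\mathbb R^3$, regularly homotopic to $f_0$, with $\mathcal W(f)=4\pi n$.*

*It is the inversion of a complete conformal minimal immersion of $\Sigma$ minus $n$ points, with finite total curvature, $n$ embedded planar ends and zero flux.*

Throughout, immersions have no branch points. In the orientable case the proof gives a meromorphic null immersion into $\mathbb C^3$ with $n$ simple poles. By the correspondence in [Br4, §4], **every compact Riemann surface of genus $g$ is therefore an unbranched null curve of every degree $n\ge 22g+14$ in the quadric $Q^3\subset\mathbb{CP}^4$.**

The constants are not claimed to be optimal, but linear growth is optimal in the orientable case, even among all conformal immersions. By Li and Yau [LY], a conformal immersion of a hyperbolic surface satisfies $\mathcal W\ge\frac12\lambda_1\operatorname{Area}=2\pi(g-1)\lambda_1$. By Mirzakhani [Mi], all large genera contain surfaces with $\lambda_1$ above a fixed positive constant.

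### Method

Alarcón and López [AL] construct meromorphic maps into the quadric $u_1u_2=\sum_{j\ge3}u_j^2$ one component at a time. They control divisors so that the zeros of $u_1$ and $u_2$ stay apart, and correct the periods within a finite-dimensional family.

We apply this separation of divisors to the **poles** as well as the zeros. The resulting ends still have high multiplicity. However, a complex inversion turns each of them into a regular point, and creates only simple poles (§3). It remains to solve the period problem with separated divisors. A rank estimate (§4) lets us do this with pole orders linear in the genus (§§5–8).

The action of complex Möbius transformations on null curves goes back to [Br3]. We use the spinor representation of Sullivan and Kusner–Schmitt [KS].

## 2. Spinors and regular homotopy

Identify symmetric $2\times2$ matrices with $\mathbb C^3$ by
$$
\begin{pmatrix}A&B\\B&C\end{pmatrix}\longleftrightarrow\big(A+C,\ i(A-C),\ 2iB\big).
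$$
The complex bilinear dot product then satisfies $x\cdot x=4\det x$. For a column vector $w=(u,v)$ put
$$
\nu(w)=ww^T=\big(u^2+v^2,\ i(u^2-v^2),\ 2iuv\big).
$$
The map $\nu$ is a double covering from $\mathbb C^2\setminus0$ onto the nonzero null vectors. With conjugation taken in $\mathbb C^3$, we have $\overline{\nu(w)}=\nu(jw)$, where $j(u,v)=(\bar v,-\bar u)$.

In matrix form, the inversion $\iota(x)=x/(x\cdot x)$ is $\frac14\varepsilon x^{-1}\varepsilon^T$, where $\varepsilon=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Hence
$$
d\iota_x\big(\nu(w)\big)=\nu\big(\tfrac i2\,\varepsilon x^{-1}w\big)\qquad\text{if }x\cdot x\ne0. \tag{1}
$$

We now attach a spin bundle to $f_0$. By polar decomposition, $df_0$ is homotopic through injective bundle maps to a conformal injection $\alpha:T\Sigma\to\mathbb R^3$. On $M$, the formula $\Phi(\xi)=\alpha(\xi)-i\alpha(i\xi)$ defines a smooth, nowhere zero, null $(1,0)$-form. The lines
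$$
\Lambda_x=\{w\in\mathbb C^2:\nu(w)\in\Phi(T_xM)\}
$$
form a line bundle, and $w\otimes w\mapsto\Phi^{-1}\nu(w)$ identifies $\Lambda\otimes\Lambda$ with $TM$.

The dual bundle $L$ of $\Lambda$ thus satisfies $L\otimes L=K$, the canonical bundle. Give $L$ the holomorphic structure that makes this identification holomorphic. Products of sections of $L$ are $(1,0)$-forms. The coordinates of $\mathbb C^2$ give a nowhere zero smooth section $\sigma^0$ of $L\oplus L$ with $\nu(\sigma^0)=\Phi$.

In the non-orientable case, write $\omega^*=\overline{\tau^*\omega}$ for functions, forms and cohomology classes. Since $\Phi^*=\Phi$, the map $j$ sends $\Lambda_x$ to $\Lambda_{\tau x}$. For a section $s$ of $L$, define $(Js)(w)=\overline{s(jw)}$. Then
$$
J^2=-1,\qquad J(\phi s)=\phi^*Js,\qquad Js\,Jt=(st)^*,\qquad \sigma^0_2=J\sigma^0_1 .
$$
In particular, $J$ preserves meromorphic sections and moves their divisors by $\tau$. Also $\nu(s,t)^*=\nu(Jt,-Js)$, so $\nu(s,Js)^*=\nu(s,Js)$.

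**Lemma 1.** *Let $f:\Sigma\to\mathbb R^3$ be a conformal immersion. Suppose that, off a finite subset of $M$, we have $2\partial f=\nu(\sigma)$ for a continuous section $\sigma$ of $L\oplus L$. Then $f$ or $-f$ is regularly homotopic to $f_0$.*

*Proof.* Since $\partial f$ is nowhere zero and $\nu$ is a covering, $\sigma$ extends to a nowhere zero section on $M$.

Any two nowhere zero sections of a real rank $4$ bundle over a surface are homotopic through such sections. In the orientable case, apply this to $\sigma$ and $\sigma^0$.

In the non-orientable case, $\nu(\sigma)^*=\nu(\sigma)$ gives $\sigma_2=\pm J\sigma_1$, with a constant sign. Replacing $(f,\sigma)$ by $(-f,i\sigma)$ if necessary, we make the sign $+$. Pairs $(s,Js)$ are the sections of the real rank $4$ bundle over $\Sigma$ with fibre $L_x\oplus L_{\tau x}$. So $\sigma$ and $\sigma^0$ are homotopic through nowhere zero pairs of this form.

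In both cases, applying $\operatorname{Re}\nu$ gives a homotopy from $df$ to $\alpha$ through injective bundle maps $T\Sigma\to\mathbb R^3$. By the Smale–Hirsch theorem [Hi], immersions whose differentials are homotopic in this sense are regularly homotopic. ∎

## 3. Separated poles give embedded planar ends

**Definition.** A pair $(s,t)$ of nonzero meromorphic sections of $L$ is *separated* if:

* **(a)** $s^2$, $st$ and $t^2$ are differentials of meromorphic functions;
* **(b)** at each point of $M$, at least one of $s,t$ is finite and nonzero;
* **(c)** $t=Js$ if $\Sigma$ is non-orientable.

Its *weight* is $\ell=\sum(2a-1)$, summed over all poles of $s$ and of $t$, where $a$ is the order of the pole.

Poles exist because $s^2$ is exact and nonzero. Each has order $a\ge2$, by (b) and because $st$ has no residues.

**Proposition 2.** *If a separated pair of weight $\ell$ exists, then the conclusion of the Theorem holds with $n=\ell$ in the orientable case and $n=\ell/2$ in the non-orientable case.*

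*Proof.* Choose a meromorphic $F=(F_1,F_2,F_3)$ with $dF=\nu(s,t)$. In the non-orientable case replace $F$ by $(F+F^*)/2$, so that $F^*=F$. For large real $R$ put
$$
\widetilde F=F-(R,0,0),\qquad \rho=\widetilde F\cdot \widetilde F,\qquad G=\widetilde F/\rho .
$$
We show that $G$ has exactly $\ell$ poles, all simple, and is an immersion elsewhere.

*Step 1: the poles of $F$.* Let $x$ be a pole of $s$ of order $a$; poles of $t$ are treated symmetrically. Choose a coordinate $z$ centred at $x$ with $t^2=dz$, and write $s/t=\mu z^{-a}(1+O(z))$ with $\mu\neq0$. Since $a\ge2$, the matrix entries of $\widetilde F$ are
$$
A=\frac{\mu^2z^{1-2a}}{1-2a}(1+O(z)),\qquad B=\frac{\mu z^{1-a}}{1-a}(1+O(z)),\qquad C=c-\frac R2+z,
$$
where $c$ is independent of $R$. Therefore
$$
\frac{\rho}{4A}=C-\frac{B^2}{A}=c-\frac R2+\frac{a^2}{(a-1)^2}\,z+O(z^2). \tag{2}
$$
For $R\ne2c$, the function $\rho$ has a pole of order exactly $m=2a-1$ at $x$. So $G$ is holomorphic at $x$. By (2), its entry $A/\rho$ has nonzero derivative there. Summing over the poles also gives $\deg\rho=\ell$.

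*Step 2: the zeros of $\rho$.* Near $x$, the functions $u=z^mF_1$ and $v=z^mF\cdot F$ are holomorphic and independent of $R$, and $u(0)\ne0$. Substituting $z=R^{-1/m}\zeta$ gives
$$
R^{-1}z^m\rho=\zeta^m-2u(z)+R^{-1}v(z)\longrightarrow\zeta^m-2u(0)\qquad(R\to\infty),
$$
locally uniformly in $\zeta$. By Hurwitz's theorem, $\rho$ has $m$ distinct zeros near $x$ for large $R$. Taken over all poles $x$, these are $\ell=\deg\rho$ distinct zeros. Hence all zeros of $\rho$ are simple. At each of them $d\rho=2\widetilde F\cdot dF\ne0$, so $\widetilde F\ne0$ and $G$ has a simple pole.

*Step 3: the remaining points.* There (1) gives $dG=\nu(\sigma)$, where $\sigma=\frac i2\varepsilon\widetilde F^{-1}(s,t)^T$ is a nowhere zero section of $L\oplus L$.

Thus $G$ is a null immersion with $\ell$ simple poles. Near a pole, $G=e/z+O(1)$ with $e\ne0$ and $e\cdot e=0$. So $X=\operatorname{Re}G$ is a complete conformal minimal immersion with finite total curvature, embedded planar ends and zero flux. In the non-orientable case $G^*=G$, so $X$ descends to the punctured surface $\Sigma$ and has $\ell/2$ ends.

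*Step 4: the real inversion.* This step is standard [Br2]. Choose $y\in\mathbb R^3$ outside the image of $X$ and put $f=\iota(X-y)$. Near an end, $X-y=\operatorname{Re}(e/z)+h$ with $h$ harmonic, and
$$
f=\frac{\operatorname{Re}(e\bar z)+|z|^2h}{\frac12|e|^2+2h\cdot\operatorname{Re}(e\bar z)+|z|^2|h|^2}.
$$
Hence $f$ extends to a real-analytic conformal immersion of $\Sigma$. The Willmore equation is Möbius invariant and holds for minimal surfaces. It therefore holds for $f$ off the ends, and everywhere by continuity.

Let $\kappa$ denote Gauss curvature. Möbius invariance of $(H^2-\kappa)\,dA$ and the Gauss–Bonnet formula give
$$
\mathcal W(f)-2\pi\chi(\Sigma)=-\int\kappa_X\,dA_X=-2\pi\big(\chi(\Sigma)-2n\big).
$$
So $\mathcal W(f)=4\pi n$.

Finally, $2\partial f=d\iota_{X-y}(dG)$. By (1) and Step 3, Lemma 1 applies. Replace $(f,X,y)$ by $(-f,-X,-y)$ if necessary. ∎

## 4. The rank of a period

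We write $H^1(M\setminus S)$ for cohomology with complex coefficients, and $[\omega]$ for the class of a form. Since $\deg L=g-1$, Riemann–Roch gives $h^0(L(bq))=b$ for every point $q$ and integer $b\ge g$.

**Lemma 3.** *Let $D$ be an effective divisor with support $S\ne\emptyset$, and let $Z$ be an effective divisor disjoint from $S$. If*
$$\deg D-|S|-2\deg Z\ge2g-1,$$
*then $H^0(K(D-Z))\to H^1(M\setminus S)$ is surjective.*

*Proof.* By the algebraic de Rham theorem for affine curves, each class is represented by a meromorphic form $\omega$ that is holomorphic off $S$. At each $x\in S$, choose a meromorphic germ $h_x$ such that $\omega-dh_x$ has at most a simple pole. At each $x\in\operatorname{supp}Z$, choose a local primitive $h_x$ of $\omega$.

The divisor $\Delta=D-S-2Z$ has $H^1(\mathcal O(\Delta))=0$. So there is a meromorphic function $h$, holomorphic off $S$, with $h-h_x\in\mathcal O(\Delta)_x$ at all these points. Then $\omega-dh\in H^0(K(D-Z))$. ∎

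**Lemma 4.** *Let $p,q\in M$, possibly equal, and let $b>g$. Let $\gamma$ be a nonzero linear functional on $H^1(M\setminus\{p,q\})$. Then the bilinear form*
$$
H^0(L(bq))\times H^0(L(bp))\to\mathbb C,\qquad (s,t)\mapsto\gamma([st])
$$
*has rank at least $b-g-1$.*

*Proof.* Put $D=bp+bq$ and $S=\{p,q\}$. We first claim that, for an effective divisor $Y$,
$$
\gamma\text{ vanishes on }H^0(K(D-Y))\ \Longrightarrow\ \deg Y\ge b-g. \tag{3}
$$
Suppose $\deg Y\le b-g-1$. Write $Y=Y_0+Z$, with $Y_0$ supported in $S$ and $Z$ disjoint from $S$. Then $D-Y_0$ is effective with support $S$, and
$$\deg(D-Y_0)-|S|-2\deg Z\ge2b-2-2\deg Y\ge2g.$$
By Lemma 3, $\gamma$ does not vanish on $H^0(K(D-Y))$. This proves (3).

By Serre duality, $\gamma$ defines an element of $H^1(\mathcal O(-D))=H^0(K(D))^\vee$, and hence an extension
$$
0\to L(-bp)\to E\to L(bq)\to0 .
$$
Its connecting map $H^0(L(bq))\to H^1(L(-bp))=H^0(L(bp))^\vee$ is our bilinear form, up to sign. Since $L(-bp)$ has negative degree, the kernel has dimension $h^0(E)$. It remains to show that $h^0(E)\le g+1$.

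We may assume $E$ has a nonzero section. It generates a line subbundle $E_1$ of degree $\ge0$. The map $E_1\to L(bq)$ is then nonzero, so its image is $L(bq-Y)$ for some effective $Y$. The extension splits when pulled back to $L(bq-Y)$. Thus its class maps to zero in $H^1(\mathcal O(Y-D))=H^0(K(D-Y))^\vee$. By (3),
$$\deg E_1=g-1+b-\deg Y\le2g-1 .$$
Since $\deg E=2g-2$, both $E_1$ and $E/E_1$ have degree in $[-1,2g-1]$. In this range, Clifford's theorem and Riemann–Roch give $h^0\le\frac12\deg+1$. Adding the two bounds gives $h^0(E)\le g+1$. ∎

## 5. Systems of quadrics

Let $V$ be a finite-dimensional vector space over $\mathbb K=\mathbb R$ or $\mathbb C$, and let $Q:V\to\mathbb K^k$ be a homogeneous quadratic map. A point $v$ is *regular* if $dQ_v$ is surjective, and *critical* otherwise. Call $Q$ *strong* if, for every nonzero linear functional $\lambda$ on $\mathbb K^k$,

* $\lambda Q$ has rank at least $2k$, when $\mathbb K=\mathbb C$;
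* $\lambda Q$ is positive definite on some $k$-dimensional subspace, when $\mathbb K=\mathbb R$.

Dimensions below are those of algebraic or semialgebraic sets over $\mathbb K$.

**Lemma 5.** *If $Q$ is strong, then $\dim Q^{-1}(0)=\dim V-k$, and the critical set has smaller dimension.*

The existence of a regular zero in the real case is due to Agrachev [AS, Ch. 20]. We include a proof.

*Proof.* The case $k=0$ is trivial, so let $k\ge1$. Over either field, each $\lambda Q$ with $\lambda\neq0$ has rank at least $2k$; over $\mathbb R$, use both $\lambda$ and $-\lambda$. The critical set is the union of the kernels of these forms over $[\lambda]\in\mathbb P^{k-1}$. Its dimension is at most
$$(\dim V-2k)+(k-1)<\dim V-k.$$
The regular zeros form a manifold of dimension $\dim V-k$, so it suffices to show that one exists. Over $\mathbb C$ this follows from $\dim Q^{-1}(0)\ge\dim V-k$.

Over $\mathbb R$ we use induction on $k$. After dividing by the common kernel of the forms, we may assume $dQ_v\ne0$ for all $v\ne0$. Fix a Euclidean norm on $V$, and let $v$ minimize $|Q|$ on the unit sphere.

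Suppose $\lambda=Q(v)\ne0$. Minimality gives $\lambda\cdot dQ_v=0$ on $v^\perp$. So $dQ_v|_{v^\perp}$ has rank at most $k-1$, and $v^\perp$ is orthogonal to $v$ for the form $\lambda\cdot Q$. This form is positive on $v$, so its negative index on $v^\perp$ is at least $k$. Hence there is $w\perp v$ with $dQ_v(w)=0$ and $\lambda\cdot Q(w)<0$. For small $\epsilon\neq0$,
$$|Q(v+\epsilon w)|=|\lambda+\epsilon^2Q(w)|<|\lambda|,\qquad |v+\epsilon w|\ge1 .$$
This contradicts minimality. Thus $Q(v)=0$.

Let $r\ge1$ be the rank of $dQ_v$. If $r=k$, we are done. Otherwise $Q$ induces a quadratic map $\ker dQ_v\to\operatorname{coker}dQ_v\cong\mathbb R^{k-r}$. It is strong, because restriction to codimension $r$ lowers an index by at most $r$. By induction it has a regular zero $w_0$. Choose $u_0$ with $dQ_v(u_0)=-Q(w_0)$, and define
$$
\Psi_\epsilon:\ker dQ_v\times V\to\mathbb R^k,\qquad \Psi_\epsilon(w,u)=dQ_v(u)+Q(w+\epsilon u).
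$$
Then $(w_0,u_0)$ is a regular zero of $\Psi_0$. So $\Psi_\epsilon$ has a regular zero for small $\epsilon\ne0$. Since $\Psi_\epsilon(w,u)=\epsilon^{-2}Q(v+\epsilon w+\epsilon^2u)$, so does $Q$. ∎

We will also use that restricting a quadratic form to a subspace of codimension $c$ lowers its rank by at most $2c$.

## 6. The orientable case

**The first spinor.** Fix $p\in M$. If $g\ge1$, the equation $[t^2]=0$ in $H^1(M\setminus p)$ consists of $2g$ homogeneous equations on the $(2g+1)$-dimensional space $H^0(L((2g+1)p))$. Choose a nonzero solution $t$. A primitive of $t^2$ is nonconstant, so $t$ has a pole at $p$, say of order $a$. The primitive has degree $2a-1$, and $g\ge1$, so
$$2\le a\le2g+1 .$$
Let $b\ge9g+5$ be any integer.

If $g=0$, take instead any $t\in H^0(L(2p))$ with a pole of order $a=2$, and any $b\ge2$. Then $t^2$ is again exact. In both cases $b\ge a+4g$.

**The linear conditions on the second spinor.** Let $Z$ be the zero divisor of $t$. It has degree $a+g-1$. Choose $q\notin\operatorname{supp}Z\cup\{p\}$, and put $V=H^0(L(bq))$. Then $tV=H^0(K(ap+bq-Z))$, and
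$$
a+b-2-2\deg Z=b-a-2g\ge2g. \tag{4}
$$
By Lemma 3, the linear map $s\mapsto[st]$ sends $V$ onto $H^1(M\setminus\{p,q\})\cong\mathbb C^{2g+1}$. Let $U$ be its kernel.

Consider the following finitely many subspaces of $U$:
$$
\{s:s(x)=0\}\ \text{ for }x\in\operatorname{supp}Z\cup\{p\},\qquad \{s:s\text{ has pole order}<b\text{ at }q\}. \tag{5}
$$
We check that each is a proper hyperplane. Let $Z_{\rm red}$ be the reduced divisor with the same support as $Z$. By (4), the divisor
$$(a-1)p+(b-1)q-Z-Z_{\rm red}$$
has degree at least $2g$, so its linear system has no base points. A general section $h$ has poles of orders exactly $a-1$ and $b-1$ at $p$ and $q$. It vanishes to order exactly $m+1$ at each point of multiplicity $m$ in $Z$. Thus $dh/t$ lies in $U$ and in none of the subspaces (5).

**The quadratic conditions.** Define
$$Q:U\to H^1(M\setminus q)\cong\mathbb C^{2g},\qquad Q(s)=[s^2].$$
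By Lemma 4, each nonzero combination of its components has rank at least
$$
b-g-1-2(2g+2)\ge4g
$$
on $U$ and on each hyperplane of $U$. (For $g=0$ there is nothing to check.) So $Q$ and these restrictions are strong.

By Lemma 5, neither the critical set nor the hyperplanes (5) meet $Q^{-1}(0)$ in a set of full dimension. Hence $Q$ has a regular zero $s$ outside all the hyperplanes (5).

The pair $(s,t)$ is separated. Indeed, $s$ is finite and nonzero at $p$ and on $Z$, and $t$ is finite and nonzero elsewhere. The weight is $2a+2b-2$. As $b$ varies, we obtain **every even $n\ge22g+10$**.

Moreover, the period map
$$
P:V\to H^1(M\setminus q)\oplus H^1(M\setminus\{p,q\}),\qquad P(s')=([s'^2],[s't])
$$
is a submersion at $s$. Its second component is linear and surjective, and $dQ_s$ is surjective on the kernel $U$ of that component.

## 7. The non-orientable case

Here the two spinors determine each other, and the equations are real. Fix $q\in M$ and put $p=\tau q$. Let $b\ge14g+7$ and $V=H^0(L(bq))$. Then $J$ maps $V$ antilinearly onto $H^0(L(bp))$.

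The space $\mathcal H=\{\eta\in H^1(M\setminus\{p,q\}):\eta^*=-\eta\}$ is a real form of $H^1(M\setminus\{p,q\})$. Since $(sJs)^*=-sJs$, we have a real quadratic map
$$
P:V\to H^1(M\setminus q)\oplus\mathcal H\cong\mathbb R^k,\qquad P(s)=([s^2],[sJs]),\qquad k=6g+1 .
$$

**Lemma 6.** *The restriction of $P$ to any complex subspace $U\subset V$ of complex codimension at most $2$ is strong.*

*Proof.* A nonzero real combination of the components of $P$ has the form
$$
\operatorname{Re}\gamma([s^2])+\beta(s,s),\qquad \beta(s,s')=\delta([s\,Js']).
$$
Here $\gamma$ and $\delta$ are complex linear functionals, not both zero, and $\delta$ is real on $\mathcal H$. The form $\beta$ is sesquilinear and real on the diagonal, hence Hermitian.

If $\delta=0$, then by Lemma 4 the form $\gamma([s^2])$ has rank at least $b-g-5\ge k$ on $U$. Writing it as a sum of squares shows that its real part is positive definite on a real $k$-dimensional subspace.

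Now let $\delta\ne0$. By Lemma 4, the complex indices of $\beta$ on $V$ satisfy
$$i_++i_-\ge b-g-1.$$
To compare them we use a function $\phi$ with $\phi\phi^*=-1$, whose existence goes back to Witt [Wi]. By Riemann–Roch there is a nonzero $\sigma\in H^0(L(q))$. Put $\phi=J\sigma/\sigma$. This is a quotient of sections of $L(p+q)$, so it has at most $g+1$ poles, counted with multiplicity. Also
$$-\sigma=J(\phi\sigma)=\phi^*\phi\,\sigma,$$
so $\phi\phi^*=-1$.

The subspace $V_0=\{s\in V:\phi s\in V\}$ has codimension at most $g+1$. On it, $\beta(\phi s,\phi s)=-\beta(s,s)$. Hence $i_+\ge i_--(g+1)$, and
$$
2i_+\ge b-2g-2\ge12g+5 .
$$
Thus $i_+\ge6g+3=k+2$.

So $\beta$ is positive definite on a complex $k$-dimensional subspace of $U$. Diagonalizing $\gamma([s^2])$ there gives a real $k$-dimensional subspace on which $\operatorname{Re}\gamma([s^2])\ge0$. The sum of the two forms is positive definite on that subspace. ∎

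By Lemmas 5 and 6, $P^{-1}(0)$ has real dimension $2b-k$. Each of the following subsets of it has smaller dimension.

1. The critical zeros.
2. The zeros lying in one of the two complex hyperplanes where $s(p)=0$, or where $s$ has pole order less than $b$ at $q$. These have dimension $2b-k-2$.
3. The zeros with $s(x)=s(\tau x)=0$ for some $x\notin\{p,q\}$. For fixed $x$ this condition has complex codimension $2$ in $V$, because $\deg L(bq)\ge2g+1$. It therefore cuts out a set of zeros of real dimension $2b-k-4$. These sets form a semialgebraic family over a real surface, so their union has dimension at most $2b-k-2$.

Choose a zero $s$ outside these subsets and put $t=Js$. The form $t^2=(s^2)^*$ is exact, so (a) holds. The section $s$ is finite and nonzero at $p$, and $t$ is finite and nonzero at $q$. Elsewhere both are finite, with no common zero.

Thus $(s,t)$ is separated of weight $2(2b-1)$, and $P$ is a submersion at $s$. As $b$ varies, we obtain **every odd $n\ge28g+13$**.

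## 8. Adding five ends

**Lemma 7.** *Let $(s,t)$ be a pair constructed in §6 or §7, giving $n$ ends. Then there is a separated pair giving $n+5$ ends.*

*Proof.* Statements about $\tau$ apply only in the non-orientable case. The function $s/t$ is nonconstant. Choose $x\in M$ where $s$ and $t$ are finite and nonzero and $d(s/t)\ne0$. Then $s$ and $t$ are also finite and nonzero at $\tau x$.

In a coordinate $z$ centred at $x$, write $s=\sum s_jz^j\sqrt{dz}$ and $t=\sum t_jz^j\sqrt{dz}$. We have $s_0t_1-s_1t_0\ne0$.

Let $V'=H^0(L(bq+3x))$. For $\tilde s\in V'$, let
$$(c_3z^{-3}+c_2z^{-2}+c_1z^{-1})\sqrt{dz}$$
be its principal part at $x$. By Riemann–Roch, $(c_1,c_2,c_3)$ identifies $V'/V$ with $\mathbb C^3$. Put $\tilde t=t$ in the orientable case and $\tilde t=J\tilde s$ otherwise.

Extend $P$ to $V'$ as follows. Integrate $\tilde s^2$ and $\tilde s\tilde t$ over fixed loops that avoid $x$ and $\tau x$ and form homology bases of $M\setminus q$ and $M\setminus\{p,q\}$. In the non-orientable case, also project the second component to $\mathcal H$ by $\eta\mapsto(\eta-\eta^*)/2$. Now consider
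$$
\widetilde P(\tilde s)=\big(P(\tilde s),\ \operatorname{Res}_x\tilde s^2,\ \operatorname{Res}_x\tilde s\tilde t,\ c_3\big).
$$
It vanishes at $s$. The differentials of its last three components at $s$ are
$$
2(s_0c_1+s_1c_2+s_2c_3),\qquad t_0c_1+t_1c_2+t_2c_3,\qquad c_3 .
$$
These vanish on $V$ and are independent on $V'/V$. Since $dP_s|_V$ is surjective, $\widetilde P$ is a submersion at $s$. So there are $\tilde s$ arbitrarily close to $s$ with $\widetilde P(\tilde s)=(0,0,0,\epsilon)$ and $\epsilon\ne0$.

For such $\tilde s$, the residue of $\tilde s\tilde t$ at $\tau x$ also vanishes, because $(\tilde s\tilde t)^*=-\tilde s\tilde t$. Therefore $\tilde s^2$ and $\tilde s\tilde t$ define classes in $H^1(M\setminus q)$ and $H^1(M\setminus\{p,q\})$. In the non-orientable case the second class lies in $\mathcal H$. So $P(\tilde s)=0$ says that both forms are exact. The form $\tilde t^2$ equals $t^2$ or $(\tilde s^2)^*$, and is exact too. This proves (a), and (c) holds by construction.

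For (b), cover $M$ by finitely many closed discs. Assign to each disc one of $s,t$ that is finite and nonzero on it. We can arrange that the discs assigned to $s$ omit $x$, and those assigned to $t$ omit $\tau x$. On each disc, the perturbed section converges uniformly to the assigned one as $\tilde s\to s$. Hence (b) holds for $\tilde s$ close to $s$.

The pole orders at $p$ and $q$ are unchanged for such $\tilde s$. There is a new pole of order $3$ at $x$, and another at $\tau x$ in the non-orientable case. Each adds $5$ to the weight, so $n$ increases by $5$. ∎

**Proof of the Theorem.** In the orientable case, §6 and Lemma 7 give separated pairs for all even $n\ge22g+10$ and all odd $n\ge22g+15$. In the non-orientable case, §7 and Lemma 7 give them for all odd $n\ge28g+13$ and all even $n\ge28g+18$. This covers every $n\ge N$, and Proposition 2 completes the proof. ∎
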